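\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calY}{{\mathcal Y}}
\DeclareMathOperator{\End}{End}
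\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title{Coleman's conjecture on endomorphism rings of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Masser and W\"ustholz bounded the discriminant of the endomorphism ring of an abelian variety over a number field in terms of the dimension, the degree of the field and the height. A conjecture attributed to Coleman predicts that the height is not needed: only finitely many rings should occur in a given dimension and degree. We deduce this conjecture from Vojta's truncated inequality for rational points over $\Q$, which is proved in a recent preprint of OpenAI. More generally, we show that in any family of abelian varieties, the points of bounded degree at which the endomorphism ring jumps are not Zariski dense. By known implications, this gives uniform bounds for torsion and isogenies of abelian varieties, and Shafarevich's conjecture on N\'eron--Severi lattices of K3 surfaces.
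\end{abstract}

\maketitle

\section{Introduction}

In what follows, varieties are integral and quasi-projective, the \textbf{degree} of a closed point is the degree of its residue field over $\Q$, and heights are absolute and logarithmic. For an abelian variety $A$, we write $\End(A)$ for its ring of endomorphisms over an algebraic closure. If $A$ is principally polarized, with Rosati involution $\dagger$, then $\|\varphi\|^2=\tr(\varphi\varphi^\dagger)$ is a positive definite integral quadratic form on $\End(A)$. Our purpose is to remove the height from the following estimate.

\begin{theorem}[\cite{MW94}]
\label{T: MW}
Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field of degree at most $d$, and let $h(A)$ be its Faltings height. Then the lattice $\End(A)$ has discriminant at most $C\max(1,h(A))^{\kappa}$, where $C$ and $\kappa$ depend only on $g$ and $d$.
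\end{theorem}

\textbf{Coleman's conjecture} (see \cite{BFGR06}, \cite{Rem18}, \cite{OSZ21}) asserts that for fixed $g$ and $d$ there are only finitely many possibilities for the ring $\End(A)$. It is convenient to study it in families.

\begin{defn}
Let $A\to V$ be an abelian scheme over a variety over a number field, with generic fibre $A_\eta$. A closed point $x\in V$ is a \textbf{jumping point} if the rank of $\End(A_x)$ exceeds the rank of $\End(A_\eta)$.
\end{defn}

Jumping points lie on countably many proper subvarieties, whose union is often Zariski dense. To control those of bounded degree we use one more Diophantine input, which was conjectured in \cite{Voj98}. Let $\Delta$ be a divisor on a projective variety $Z$ over $\Q$, and fix a projective model of $Z$ over $\Z$. For $z\in (Z\setminus\Delta)(\Q)$, let $N^{(1)}(\Delta,z)$ be the sum of $\log p$ over the primes at which $z$ meets the closure of $\Delta$.

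\begin{theorem}[Vojta's inequality, \cite{OAI26}]
\label{T: Vojta}
Let $Z$ be a smooth projective variety over $\Q$, let $\Delta$ be a simple normal crossings divisor, let $L$ be ample, and let $\ve>0$. Then
\[
h_{K_Z+\Delta}(z)\leq N^{(1)}(\Delta,z)+\ve h_L(z)+O(1)
\]
for all $z\in Z(\Q)$ outside a proper closed subset of $Z$.
\end{theorem}

The proof of Theorem \ref{T: Vojta} is a very recent preprint, accompanied by a Lean formalization; the underlying estimate is restated in \cite[\S2.1]{Bac26}. We take the theorem as a black box and use it once, in Lemma \ref{L: Bogomolov}. Independently of \cite{OAI26}, this paper therefore shows that the results below follow from Vojta's conjecture for rational points over $\Q$.

Our main result is the following.

\begin{theorem}
\label{T: main}
Let $A\to V$ be an abelian scheme over a variety over a number field, and let $d\geq1$. Then the jumping points of degree at most $d$ are not Zariski dense in $V$.
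\end{theorem}

\begin{cor}[Coleman's conjecture]
\label{C: Coleman}
Fix $g$ and $d$. As $A$ ranges over the abelian varieties of dimension $g$ over number fields of degree at most $d$, the rings $\End(A)$ fall into finitely many isomorphism classes.
\end{cor}

R\'emond \cite{Rem18} and Orr, Skorobogatov and Zarhin \cite{OSZ21} showed that Coleman's conjecture implies several other uniformity conjectures. One of them is the uniform boundedness of torsion, which for elliptic curves is Merel's theorem \cite{Mer96}. We list these consequences in \S\ref{S: application}. We make no claim of effectivity.

Jumping points have been studied by several methods. Masser \cite{Mas96} used Theorem \ref{T: MW} to show that those of bounded degree are sparse when counted by height. Over a one-dimensional base, the uniform open image theorem of Cadoret and Tamagawa, together with Faltings' isogeny theorem, gives a complete answer.

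\begin{theorem}[\cite{CT13}]
If $V$ is a curve, then it has only finitely many jumping points of degree at most $d$.
\end{theorem}

In another direction, Tsimerman's lower bound for Galois orbits settles the case of complex multiplication.

\begin{theorem}[\cite{Tsi18}, \cite{OS18}]
Up to isomorphism over $\overline\Q$, only finitely many abelian varieties of dimension $g$ with complex multiplication can be defined over number fields of degree at most $d$.
\end{theorem}

Abramovich and V\'arilly-Alvarado \cite{AV17} showed that Vojta's conjecture bounds full level structures on abelian varieties. Their argument applies the inequality on a moduli space. Closer to our argument is that of Granville and Stark \cite{GS00}, who used a uniform $abc$ conjecture to bound the height of a CM elliptic curve by the logarithm of its discriminant. We know of no earlier deduction of Corollary \ref{C: Coleman} from Vojta's conjecture.

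The proof has two ingredients. The first is a semipositivity property of rational points. We show that the tangent lattice at a sufficiently general rational point of height $H$ has a full set of independent vectors of length $e^{o(H)}$. Such a vector acts on the values of functions like a derivation of $\Q$. Statements of this kind are predicted by Vojta's tautological conjecture \cite{Voj11}, which is modelled on an inequality of McQuillan. Pasten \cite{Pas22} showed that small arithmetic derivations and the $abc$ conjecture are essentially equivalent, and the slopes of tangent lattices were studied by Peyre \cite{Pey17}. Vojta's inequality controls only the determinant of the lattice. To control all of its slopes we use the algebraicity theorem of Campana and P\u{a}un \cite{CP19}, which extends work of Bost and of Bogomolov and McQuillan.

The second ingredient is that the equations for the persistence of an endomorphism are indexed by a positive bundle, namely a piece of the square of the Hodge bundle. We regard a jumping point $x$ of degree $e$, together with the most positive part $E$ of this bundle at $x$, as a rational point $y$ on the symmetric power of a Grassmann bundle $\calQ$:
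\[
\xymatrix{
\Spec \Q(x)\ar[r]\ar[d] & \calW\ar[r]\ar[d] & \calQ\times\Sym^{e-1}\calQ\ar[d]\ar[r] & \calQ\\
\Spec\Q\ar[r]^-{y} & \calY\ar[r] & \Sym^e\calQ. &
}
\]
We transport an extra endomorphism of $A_x$ by the Gauss--Manin connection in the direction of a short tangent vector at $y$, and pair it with $E$. The leading term is a nonzero linear form on $E$. It is integral for crystalline reasons, and it is small at infinity by Theorem \ref{T: MW}. This contradicts the positivity of $E$.

The short tangent vectors are constructed in \S\ref{S: tangent}. In \S\ref{S: Hodge} we reduce Theorem \ref{T: main} to a statement about one irreducible variation of Hodge structure. The local estimates for parallel transport are proved in \S\ref{S: local}, and \S\ref{S: sym} assembles these into the proof of Theorem \ref{T: main}. In \S\ref{S: application} we deduce Coleman's conjecture and its consequences.

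\section{Tangent vectors at rational points}
\label{S: tangent}

The aim of this section is Theorem \ref{T: derivation}, which provides small derivations at a generic sequence of rational points. Abelian varieties play no role here.

\subsection{Slopes along a generic sequence}

A sequence of closed points of a variety is \textbf{generic} if each proper closed subset contains only finitely many of its terms. Over a number field, a Zariski dense set of closed points contains a generic sequence. Any sequence has a subsequence that is generic in some closed subvariety.

Throughout this section, $Y$ is a smooth projective variety over $\Q$ of positive dimension, $(y_n)$ is a generic sequence in $Y(\Q)$, and $H_n\to\infty$ are real numbers such that $h_L(y_n)=O(H_n)$ for an ample $L$. We will often \textbf{adjoin data} in the following way. Suppose that the $y_n$ lift to rational points $y_n'$ of height $O(H_n)$ on a projective $Y$-scheme. A subsequence of $(y_n')$ is generic in a subvariety that dominates $Y$. Any smooth projective birational model $Y'$ of that subvariety then satisfies the same hypotheses as $Y$.

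After passing to a subsequence, the limit
\[
\alpha(L)=\lim_{n\to\infty} h_L(y_n)/H_n
\]
exists for every line bundle $L$ on $Y_{\overline\Q}$, and depends only on the numerical class of $L$. Since the sequence is generic, $\alpha$ is nonnegative on effective divisors. Hence $\alpha$ is a movable curve class on $Y_\C$, by \cite{BDPP13}. It is Galois invariant because the $y_n$ are rational.

\begin{lemma}
\label{L: Bogomolov}
Let $f\colon Y\dashrightarrow Z$ be a dominant rational map over $\Q$, with $q=\dim Z\geq1$. Let $\calM\subseteq\Omega^q_Y$ be an invertible subsheaf that is generically equal to $f^*\Omega^q_Z$. Then $\alpha(\calM)\leq0$.
\end{lemma}

\begin{proof}
We may replace $Y$ and $Z$ by birational modifications, and $\calM$ by its pullback. By weak toroidalization \cite[Theorem 1.1]{ADK13}, we may then assume that $f\colon(Y,D)\to(Z,\Delta)$ is a toroidal morphism of smooth projective varieties with simple normal crossings boundaries. In particular $f^*\Omega^1_Z(\log\Delta)$ is a subbundle of $\Omega^1_Y(\log D)$. So $f^*(K_Z+\Delta)$ is a subbundle of $\Omega^q_Y(\log D)$, and it contains $\calM$.

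Let $B=(f^{-1}\Delta)_{\mathrm{red}}$, and let $z$ be a local equation of $B$ at a general point of one of its components. Along $z=0$, the logarithmic vector field $z\partial_z$ has nonzero image in $f^*T_Z(-\log\Delta)$. Its contraction with a generator of $f^*(K_Z+\Delta)$ is therefore nonzero along $z=0$, as a logarithmic form. Its contraction with a regular $q$-form vanishes there. Hence $\calM\subseteq f^*(K_Z+\Delta)(-B)$, and for large $n$,
\[
h_\calM(y_n)\leq h_{K_Z+\Delta}(f(y_n))-h_B(y_n)+O(1).
\]
Outside a fixed finite set of primes, $f(y_n)$ meets $\Delta$ only where $y_n$ meets $B$. Thus $N^{(1)}(\Delta,f(y_n))\leq h_B(y_n)+O(1)$. The sequence $f(y_n)$ is generic in $Z$ and has height $O(H_n)$, so Theorem \ref{T: Vojta} gives $h_\calM(y_n)\leq o(H_n)$.
\end{proof}

The $\alpha$-slope of a nonzero torsion-free sheaf on $Y_\C$ is the value of $\alpha$ on its determinant, divided by its rank. Harder--Narasimhan filtrations exist for this slope, and minimal slopes add under tensor products modulo torsion \cite{GKP16}. We need the following theorem.

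\begin{theorem}[\cite{CP19}, Theorem 1.1]
\label{T: CP}
A foliation on a complex projective manifold whose minimal slope with respect to some movable class is positive has algebraic leaves.
\end{theorem}

\begin{prop}
\label{P: slope}
Every invertible subsheaf $\calL\subseteq\Omega^1_Y$ satisfies $\alpha(\calL)\leq0$.
\end{prop}

\begin{proof}
Suppose that $\alpha(\calL)>0$. Write $T=T_{Y_\C}$. Let $\calG$ be the largest term of the Harder--Narasimhan filtration of $T$ with positive minimal slope, or $0$ if there is none. All slopes of $T/\calG$ are at most $0$. The nonzero map $T\to\calL^{-1}$ kills $\calG$, so some slope of $T/\calG$ is negative. Therefore $\calM=\det(T/\calG)^{-1}$ satisfies $\alpha(\calM)>0$. It is an invertible subsheaf of $\Omega^q_{Y_\C}$, where $q\geq1$ is the rank of $T/\calG$.

The Lie bracket $\bigwedge^2\calG\to T/\calG$ vanishes by comparison of slopes. So $\calG$ is a foliation, and its leaves are algebraic by Theorem \ref{T: CP}. By uniqueness of the filtration and Galois invariance of $\alpha$, the foliation is defined over $\Q$, and so is its field of rational first integrals. This field defines a map $f\colon Y\dashrightarrow Z$ over $\Q$, with $Z=Y$ if $\calG=0$, such that $\calM$ is generically $f^*\Omega^q_Z$. This contradicts Lemma \ref{L: Bogomolov}.
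\end{proof}

\subsection{Short vectors}

Choose a projective model of $Y$ over $\Z$ on which $T_Y$ extends to a vector bundle, and a continuous metric on $T_Y$. Each tangent space $T_{y_n}Y$ then contains a Euclidean lattice $T_n$.

\begin{cor}
\label{C: short}
Let $\ve>0$. For large $n$, the lattice $T_n$ contains $\dim Y$ linearly independent vectors of length at most $e^{\ve H_n}$.
\end{cor}

\begin{proof}
Suppose not. By Mahler's transference theorem, for infinitely many $n$ the dual lattice contains a primitive vector $\eta_n$ of length $O(e^{-\ve H_n})$. It defines a point $y_n'$ of the bundle of lines in $\Omega^1_Y$. If $\calL$ is the tautological subbundle, then
\[
h_\calL(y_n')=-\log\|\eta_n\|+O(1)\geq\ve H_n-O(1).
\]
Since $\calL^{-1}$ is relatively ample, $y_n'$ has height $O(H_n)$. Adjoin these data to obtain $\mathrm{pr}\colon Y'\to Y$. The composite $\calL\to\mathrm{pr}^*\Omega^1_Y\to\Omega^1_{Y'}$ is injective because $\mathrm{pr}$ is generically smooth. On $Y'$ we have $\alpha(\calL)\geq\ve$, contrary to Proposition \ref{P: slope}.
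\end{proof}

\subsection{Explicit form in terms of functions}

We need a logarithmic version of Corollary \ref{C: short}. For a tangent vector $\xi$ at $y$ and a function $f$ that is invertible at $y$, write $\xi\log f=\xi(f)/f(y)$.

\begin{defn}
Let $\Sigma\subset\Q(Y)^\times$ be a finite set of functions that are invertible at $y\in Y(\Q)$. A vector $\xi\in T_yY$ is \textbf{admissible} for $\Sigma$ if for every prime $p$ there is a number $\xi(p)\in\Z_p$ such that
\begin{equation}
\label{E: admissible}
\xi\log f-v_p(f(y))\,\frac{\xi(p)}{p}\in\Z_p\qquad\text{for all }f\in\Sigma.
\end{equation}
\end{defn}

The admissible vectors form a group. One should think of $\xi(p)$ as the derivative of $p$; it is the same for all $f$.

\begin{theorem}
\label{T: derivation}
Let $\Sigma\subset\Q(Y)^\times$ be finite and let $\ve>0$. For infinitely many $n$, the space $T_{y_n}Y$ has a basis of admissible vectors $\xi$ with $|\xi\log f|\leq e^{\ve H_n}$ for all $f\in\Sigma$.
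\end{theorem}

\begin{proof}
We adjoin a factorization of the numbers $f(y_n)$. Let $\nu$ be a large integer. For a prime $p$, let $m(p)$ be the integer vector in $(-\nu/2,\nu/2]^\Sigma$ that is congruent to $(v_p(f(y_n)))_{f\in\Sigma}$ modulo $\nu$. For each nonzero integer vector $m$ in this box, let $a_m$ be the product of the primes with $m(p)=m$. Then
\begin{equation}
\label{E: factor}
f(y_n)=\pm\, c_f^{\,\nu}\prod_{m\neq0}a_m^{m_f}
\end{equation}
for positive rational numbers $c_f$ with $|v_p(c_f)|\leq2|v_p(f(y_n))|/\nu$. Let $s_f\in2^\Z$ satisfy $1\leq|f(y_n)|/s_f^\nu<2^\nu$, and let $C_n$ be the product of the numerators and denominators of all the $c_f$. We have
\[
\log C_n+\sum_f|\log s_f|\leq\beta H_n/\nu+O(1),
\]
with $\beta$ independent of $\nu$. Fix $\nu$ so that $\beta/\nu<\ve/3$.

The numbers $a_m,c_f,s_f$ have height $O(H_n)$. Pass to a subsequence on which the signs in \eqref{E: factor} are constant, and adjoin these numbers. We obtain $Y'\to Y$ on which $a_m,c_f,s_f$ are rational functions and \eqref{E: factor} is an identity. Choose the model $Y'$ so that $a_m$, $c_f$, $s_f$ and $f/s_f^\nu$ are all morphisms to $\PP^1$. There is then an integer $N\geq1$, independent of $n$, with the following property. If $u$ is one of these functions or its inverse, and $\xi'$ lies in the tangent lattice at $y_n'$, then $N\xi'(u)$ is $p$-integral whenever $u(y_n')$ is. Also, $|\xi'\log u|\ll(|u(y_n')|+|u(y_n')|^{-1})\|\xi'\|$.

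By Corollary \ref{C: short}, the tangent space at $y_n'$ has a basis of lattice vectors $\xi'$ of length at most $e^{\ve H_n/3}$. Put $\xi=NC_n\xi'$. Differentiating \eqref{E: factor} gives
\[
\xi\log f=\nu\,\xi\log c_f+\sum_{m\neq0}m_f\,\xi\log a_m.
\]
Each $\xi\log c_f$ is an integer, and each $\xi\log a_m$ lies in $a_m^{-1}C_n\Z$. The $a_m$ are squarefree and pairwise coprime. If $p\mid C_n$ or $m(p)=0$, all terms are therefore $p$-integral, and \eqref{E: admissible} holds with $\xi(p)=0$. Otherwise $v_p(f(y_n))=m(p)_f$, and \eqref{E: admissible} holds with $\xi(p)=p\,\xi\log a_{m(p)}$.

At the real place, $\xi\log f=\xi\log(f/s_f^\nu)+\nu\,\xi\log s_f=O(e^{2\ve H_n/3})$. Finally, $Y'\to Y$ is smooth at $y_n'$ for large $n$, so the images of the vectors $\xi$ span $T_{y_n}Y$.
\end{proof}

\section{Jumping points and Hodge classes}
\label{S: Hodge}

From now until the end of \S\ref{S: sym}, we suppose that Theorem \ref{T: main} is false, and we fix a counterexample $A\to V$ over a number field $k$. We take $\dim V$ to be minimal among all counterexamples, for all $k$ and $d$. Then $\dim V\geq1$. In this section we isolate the part of the cohomology in which the jumps occur, and show that its Hodge bundle is big.

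\subsection{An irreducible summand}

At the cost of increasing $d$, we may enlarge $k$ and replace $V$ by any variety that is dominant and generically finite over it. We may also replace $A$ by an isogenous abelian scheme. So we assume that $V$ is smooth and geometrically irreducible, and that $A$ has relative dimension $g$, a principal polarization and a full level $3$ structure. All endomorphisms of a fibre $A_x$ are then defined over the residue field of $x$ \cite{Sil92}. By Gabber's lemma \cite{Del85}, we may also assume that $V$ is a dense open subset of the generic fibre of an integral projective scheme $\calV$ over $\Z$, and that $A$ extends to a semi-abelian scheme $G$ over $\calV$. Let $\omega=(\Lie G)^\vee$.

Fix an embedding $k\subset\C$. Passing to a further cover, we assume that the Zariski closure $\mathbf M$ of the monodromy group of $H_1(A_x,\Q)$ on $V(\C)$ is connected.

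Let $\calH$ be the first de Rham homology of $A/V$, with its Gauss--Manin connection $\nabla$. Using the polarization, we write its Hodge filtration as $0\to\omega\to\calH\to\Lie A\to0$. Thus
\[
F^1\End(\calH)=\Hom(\Lie A,\omega)=\omega\otimes\omega.
\]
We denote the trace pairing on $\End(\calH)$ by $\langle\ ,\ \rangle$.

The spaces $\VV_x=\End H_1(A_x,\Q)$ form a polarized variation of Hodge structure of weight $0$, and the Hodge classes in $\VV_x$ are $\End(A_x)\otimes\Q$. Let $\VV_0\subseteq\VV$ consist of the classes that remain Hodge under all parallel transport; its fibre is $\End(A_\eta)\otimes\Q$. Decompose $\VV_0^\perp$ as an orthogonal sum of irreducible subvariations, each contained in an eigenspace of $\dagger$. At a jumping point, one of the summands contains a nonzero Hodge class. Hence there is an irreducible summand $U$ for which the set
\[
J=\{x\in V(\overline k): x\text{ has degree at most }d\text{, and }U_x\text{ contains a nonzero Hodge class}\}
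\]
is Zariski dense. No nonzero local section of $U$ is Hodge on a nonempty open subset of $V(\C)$, since such a section would lie in $\VV_0$. The trace pairing is nondegenerate on $U$, because it agrees there with the polarization up to sign.

The projector onto $U$ is horizontal, and it is absolutely Hodge by \cite{Del82}. After enlarging $k$, the bundle attached to $U$ is therefore a direct summand of $(\End(\calH),\nabla,F^\bullet)$ defined over $k$.

\begin{lemma}
\label{L: generate}
If $\varphi\in U_x$ is a nonzero Hodge class, then the $\mathbf M$-orbit of $\varphi$ spans $U_x$.
\end{lemma}

\begin{proof}
The group $\mathbf M$ is normal in the generic Mumford--Tate group \cite{And92}, so $\Lie\mathbf M$ is a Hodge substructure of $\VV_x$. The span of the orbit is generated by $\varphi$ under $\Lie\mathbf M$, so it is a Hodge substructure of $U_x$. The orthogonal projector onto it is invariant under monodromy and is Hodge at $x$. By the theorem of the fixed part it is Hodge everywhere. As $U$ is irreducible, the projector is the identity.
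\end{proof}

\subsection{Positivity}

\begin{lemma}
\label{L: immersive}
The period map of $U$ is generically an immersion.
\end{lemma}

\begin{proof}
On a dense open set, the kernel of the differential of the period map is a foliation defined over $k$. Its leaves are algebraic by \cite[Theorem 1.1]{BBT23}. After shrinking $V$, they are the fibres of a smooth surjective morphism $\rho\colon V\to B$ over $k$ with geometrically connected fibres. The Hodge structure on $U$ is locally constant along these fibres.

Suppose that $\dim B<\dim V$. After shrinking $B$ and enlarging $k$, choose a geometrically irreducible subvariety $V'\subset V$ that is finite \'etale over $B$. The points $x'\in V'$ above $\rho(J)$ have bounded degree and are Zariski dense in $V'$, and each $U_{x'}$ contains a nonzero Hodge class. By minimality of $\dim V$, some such $x'$ is not a jumping point of $A|_{V'}$. A nonzero Hodge class in $U_{x'}$ then remains Hodge near $x'$ in $V'(\C)$. Moving along the fibres of $\rho$, we see that it remains Hodge near $x'$ in $V(\C)$. This is a contradiction.
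\end{proof}

After blowing up $\calV$, we may assume that its generic fibre $\overline V$ is smooth, and that $\overline V\setminus V$ is a normal crossings divisor. The local monodromies are unipotent, and $\omega\otimes\omega$ is the term $F^1$ of the canonical extension of $\End(\calH)$ \cite[Chapter VI]{FC90}. The term $F^1$ of the canonical extension of $U$ is a direct summand of it. After a further blow-up with centre in the closed fibres, this summand extends to a subbundle
\[
\calF\subseteq\omega\otimes\omega\quad\text{on }\calV.
\]

\begin{cor}
\label{C: big}
The line bundle $\det\calF$ is big on $\overline V$.
\end{cor}

\begin{proof}
The canonical extension of the Griffiths line bundle of a polarized variation with unipotent local monodromy is big when the period map is generically immersive; see \cite{Gri70} and \cite[\S6]{BBT23}. The Hodge types of $U$ lie among $(1,-1)$, $(0,0)$ and $(-1,1)$. Its Griffiths bundle $\det F^1\otimes\det F^0$ is therefore $(\det\calF)^{\otimes2}$, up to torsion.
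\end{proof}

\section{Parallel transport of an endomorphism}
\label{S: local}

This section bounds, at each place, the failure of an endomorphism to preserve the Hodge filtration when it is transported along an arc. If $\varphi$ is an endomorphism of one fibre of a family, we write $\varphi^\nabla$ for the horizontal section of $\End(\calH)$ through $\varphi$.

\subsection{Finite places}

Let $R$ be a complete regular local ring of dimension $2$ with residue field $\overline\F_p$ and regular parameters $\pi,t$. Assume that $\calO=R/tR$ has characteristic $0$, and let $K=\Frac\calO$. The $t$-adic completion of $R[1/\pi]$ is $K[[t]]$, where we use the unique coefficient field containing the Witt ring of $\overline\F_p$. The ring $R/t^{r+1}$ embeds in $K[t]/t^{r+1}$, and it meets $t^rK$ in $t^r\calO$.

\begin{prop}
\label{P: finite}
Let $G$ be a semi-abelian scheme over $R$ whose restriction $A$ to $R[1/\pi]$ is a principally polarized abelian scheme. Let $\varphi$ be an endomorphism over $K$ of the fibre at $t=0$, and let $s$ be a section of $\omega\otimes\omega$ over $R$. If
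\[
\langle\varphi^\nabla,s\rangle\equiv c\,t^r\pmod{t^{r+1}}\qquad\text{in }K[[t]],
\]
with $c\in K$, then $r!\,c\in\calO$.
\end{prop}

\begin{proof}
We replace $A$ by a $1$-motive with good reduction, and then use the crystalline nature of its de Rham homology.

By \cite[Chapters II and III]{FC90}, $A$ is uniformized by a $1$-motive $M=[\Lambda\xrightarrow{\iota}\widetilde G]$. Here $\Lambda$ is a lattice, and the Raynaud extension $\widetilde G$ is an extension of an abelian scheme over $R$ by a split torus $T$. The periods are units at every height one prime where $G$ is abelian, and so at every such prime other than $(\pi)$. We can therefore write
\[
\iota=\iota_0\cdot\pi^b,\qquad\iota_0\colon\Lambda\to\widetilde G(R),\quad b\colon\Lambda\to X_*(T),
\]
as in \cite[\S4]{Ray94}. Thus $M_0=[\Lambda\xrightarrow{\iota_0}\widetilde G]$ is a $1$-motive over $R$.

We recall how their de Rham homologies are related; see \cite[III.9]{FC90} and \cite[\S1.3]{Mad19}. The universal vector extensions of $M$ and $M_0$ have the same underlying group, since both are pulled back from $M/T=M_0/T$. Over $K[t]/t^{r+1}$, the universal vector extension of $A$ is the analytic quotient of this group by $\Lambda$. Taking Lie algebras, we identify $\calH$ over $K[t]/t^{r+1}$ with the base change of the free $R$-module $\calH(M_0)$. The Hodge filtration of $\calH(M_0)$ has graded pieces $\omega$ and $\Lie G$, with their $R$-structures, so $s\in\End_R\calH(M_0)$. Since $\iota$ and $\iota_0$ differ by $\pi^b$, the two Gauss--Manin connections are related by
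\begin{equation}
\label{E: connection}
\nabla=\nabla_0\pm N\,d\pi/\pi,
\end{equation}
where $N$ is the $\nabla_0$-horizontal map $\calH(M_0)\to\Lambda\otimes R\xrightarrow{b}\Lie T\to\calH(M_0)$. The sign plays no role.

By functoriality of uniformization, $\varphi$ induces compatible endomorphisms of $\Lambda$ and $\widetilde G_\calO$. As $\pi$ is a uniformizer of $\calO$, the map $b$ is the valuation of $\iota$ at $t=0$. So $\varphi$ commutes with $b$, and hence with $\iota_0$ and $N$. In particular $\varphi$ is an endomorphism of $M_0\otimes\calO$. Its $\nabla_0$-horizontal extension still commutes with $N$, and therefore equals $\varphi^\nabla$ by \eqref{E: connection}.

Now consider the ring
\[
R'=\sum_{j=0}^r R\,\frac{t^j}{j!}\ \subset\ K[t]/t^{r+1}.
\]
The kernel of $R'\to\calO$ has nilpotent divided powers. The de Rham homology of a $1$-motive is a crystal for such thickenings, functorially in the $1$-motive, and this crystal defines the Gauss--Manin connection \cite{AB11}. Thus $\varphi$ induces an endomorphism of $\calH(M_0)\otimes_RR'$, which becomes $\varphi^\nabla$ over $R'\otimes\Q=K[t]/t^{r+1}$. It follows that $c\,t^r\in R'$. Since $r!\,R'\subseteq R/t^{r+1}$, we obtain $r!\,c\in\calO$.
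\end{proof}

\subsection{Infinite places}

\begin{prop}
\label{P: infinite}
Let $A$ be a principally polarized family of abelian varieties of dimension $g$ over the complex disc $|t|<\rho$, and let $\varphi\in\End(A_0)$. Let $s$ be a holomorphic section of $\omega\otimes\omega$ whose Hodge norm is everywhere at most $C$. Then the coefficient of $t^r$ in $\langle\varphi^\nabla,s\rangle$ is $O(C\|\varphi\|\rho^{-r})$, with a constant depending only on $g$ and $r$.
\end{prop}

\begin{proof}
Trivialize $\calH$ by $\nabla$. Then $\omega_t$ is the graph of a map $Z(t)\colon\omega_0\to\overline{\omega}_0$, where $Z$ is holomorphic, $Z(0)=0$, and $\|Z(t)\|<1$ by the Riemann relations. By the Schwarz lemma, $\|Z(t)\|\leq1/2$ for $|t|\leq\rho/2$. On this smaller disc, the Hodge norms at $t$ and at $0$ are therefore comparable. The Hodge norm of $\varphi$ at $0$ is $\|\varphi\|$, so $|\langle\varphi^\nabla,s\rangle|\ll C\|\varphi\|$ there. Now apply Cauchy's inequality.
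\end{proof}

\section{Passage to the symmetric power}
\label{S: sym}

We now turn the points of $J$ into rational points of an auxiliary variety. We then combine \S\ref{S: tangent} and \S\ref{S: local} to reach a contradiction. Implied constants in this section do not depend on $n$.

\subsection{The auxiliary variety}

Choose a generic sequence $(x_n)$ in $J$. Let $K_n\subset\C$ be the residue field of $x_n$, and let $H_n$ be the height of $x_n$ for an ample line bundle on $\overline V$. We may assume that $[K_n:\Q]=e$ is constant. By Northcott's theorem, $H_n\to\infty$.

The Faltings height of $A_{x_n}$ is $O(H_n)$. By Theorem \ref{T: MW} and Minkowski's second theorem, $\End(A_{x_n})\otimes\Q$ has a basis of endomorphisms of length $H_n^{O(1)}$. One of them has nonzero orthogonal projection to $U_{x_n}$. The projector has a fixed denominator, so we obtain
\begin{equation}
\label{E: phi}
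0\neq\varphi_n\in\End(A_{x_n})\cap U_{x_n},\qquad\|\varphi_n\|\leq H_n^{O(1)}.
\end{equation}

Fix a continuous Hermitian metric on $\omega$ over all complex points of $\calV$, invariant under conjugation. The point $x_n$ extends to $\Spec\calO_{K_n}\to\calV$, and $x_n^*\calF$ is a Hermitian vector bundle. We normalize Arakelov degrees by dividing by $e$. By Corollary \ref{C: big}, there is a constant $c_0>0$ such that the slope of $x_n^*\calF$ is at least $c_0H_n$ for large $n$. Let $E_n\subseteq x_n^*\calF$ be the first term of its Harder--Narasimhan filtration. It is semistable of slope at least $c_0H_n$, so
\begin{equation}
\label{E: positive}
\text{every quotient line bundle of $E_n$ has degree at least }c_0H_n.
\end{equation}

We may assume that $E_n$ has constant rank. Let $\calQ\to\calV$ be the Grassmann bundle of subbundles of $\calF$ of that rank, with tautological subbundle $\calE$. The pair $(x_n,E_n)$ is a $K_n$-point of $\calQ$. It has height $O(H_n)$, because $(\det\calE)^{-1}$ is relatively ample and $E_n$ has nonnegative degree. Its $e$ conjugates form a point
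\[
y_n\in(\Sym^e\calQ)(\Q),
\]
again of height $O(H_n)$. Here the symmetric power is taken over $\Z$.

Pass to a subsequence that is generic in a subvariety of $(\Sym^e\calQ)_\Q$. Let $Y$ be a resolution of that subvariety, and let $\calY\to\Sym^e\calQ$ be a projective model of $Y$ over $\Z$. Then $Y$, $(y_n)$ and $(H_n)$ satisfy the hypotheses of \S\ref{S: tangent}. Let $\calW\to\calY$ be the pullback of the finite morphism
\[
\calQ\times\Sym^{e-1}\calQ\to\Sym^e\calQ.
\]
Through the first factor, $\calW$ carries the semi-abelian scheme $G$ and the bundle $\calE\subseteq\omega\otimes\omega$.

Over a suitable dense open subset $Y^\circ\subseteq Y$, the scheme $\calW$ restricts to a finite \'etale cover $W\to Y^\circ$ of degree $e$ that maps to $V$. Its fibre over $y_n$ is a single closed point $w_n$, with residue field $K_n$. Hence $W$ is irreducible, it dominates $V$, and $(w_n)$ is generic in $W$.

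\subsection{The leading term}

On $W$, put $\calE_0=\calE$, and let $\calE_{j+1}$ be generated by $\calE_j$ and its covariant derivatives. These sheaves lie in the summand of $\End(\calH)$ attached to $U$. Their ranks are at most $4g^2$. After shrinking $Y^\circ$, the sheaf $\calE_{4g^2}$ is therefore a nonzero subbundle stable under $\nabla$. After blowing up, we may also assume that $D=Y\setminus Y^\circ$ is a simple normal crossings divisor.

For a local section $s$ of $\calE$, the pairing $\langle\varphi_n^\nabla,s\rangle$ is an element of the completed local ring of $W$ at $w_n$.

\begin{lemma}
\label{L: order}
For some $s$, the function $\langle\varphi_n^\nabla,s\rangle$ vanishes to order at most $4g^2$ at $w_n$.
\end{lemma}

\begin{proof}
Otherwise, differentiating at most $4g^2$ times shows that $\varphi_n$ is orthogonal to the fibre of $\calE_{4g^2}$ at $w_n$. The component of $W\times_k\C$ through $w_n$ dominates $V_\C$. Its monodromy group thus has finite index in that of $V_\C$, and is Zariski dense in the connected group $\mathbf M$. So the fibre of $\calE_{4g^2}$ is $\mathbf M$-stable. By Lemma \ref{L: generate} it is orthogonal to all of $U_{x_n}$, which contradicts the nondegeneracy of the pairing on $U$.
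\end{proof}

Let $r\leq4g^2$ be the least order of vanishing as $s$ varies. We may assume that $r$ is independent of $n$. By minimality, the part of degree $r$ of $\langle\varphi_n^\nabla,s\rangle$ depends only on $s(w_n)$. Since $W$ is \'etale over $Y$, we obtain a nonzero homogeneous polynomial map of degree $r$,
\[
P_n\colon T_{y_n}Y\longrightarrow\Hom_{\calO_{K_n}}(E_n,K_n).
\]
It has the following property. If $\gamma$ is a formal arc through $w_n$ with parameter $t$ and tangent vector $\xi$, and $s$ is a section of $\gamma^*\calE$, then
\begin{equation}
\label{E: leading}
\langle\varphi_n^\nabla,s\rangle\equiv P_n(\xi)(s(0))\,t^r\pmod{t^{r+1}}.
\end{equation}
We are free to use a different arc at each place of $K_n$.

\subsection{Construction of the arcs}

Cover $Y$ by finitely many affine charts with \'etale coordinates $z=(z_i)$, such that $D$ is contained in $\prod_iz_i=0$ in each chart. Let $\Sigma$ be the set of all these coordinates. For large $n$ they are invertible at $y_n$.

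Choose a multiple $N_0$ of $e!$ with the following properties. The charts spread out to a cover of $\calY[1/N_0]$ by charts that are \'etale over affine space. In each of them, over the complement of $\prod_iz_i=0$, the scheme $\calW$ is \'etale and $G$ is abelian.

\begin{lemma}
\label{L: integral}
There is an integer $N_1\geq1$ such that, for all large $n$ and all admissible $\xi\in T_{y_n}Y$,
\[
r!\,P_n(N_1\xi)(E_n)\subseteq\calO_{K_n}.
\]
\end{lemma}

\begin{proof}
Fix a place of $K_n$ above $p$. We construct a ring $R$ as in \S\ref{S: local} and a morphism $\gamma\colon\Spec R\to\calW$ with three properties. At $t=0$ it is the point $w_n$ at the given place; its tangent vector is $N_1\xi$; and $\gamma^*G$ is abelian over $R[1/\pi]$. Every element of $E_n\otimes\calO$ lifts to a section of the free module $\gamma^*\calE$. The lemma then follows from \eqref{E: leading} and Proposition \ref{P: finite}. Since $\calW$ is finite over $\calY$ and $R$ is normal, it is enough to construct the morphism to $\calY$ and to lift it over $R[1/\pi]$.

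\textbf{Case 1}: $p\nmid N_0$. The vector $N_1\xi$ is admissible, so we may rename it $\xi$. Choose a chart that contains the reduction of $y_n$. Put
\[
m_i=v_p(z_i(y_n))\geq0,\qquad a=p+\xi(p)t,\qquad\kappa_i=\xi\log z_i-m_i\xi(p)/p.
\]
By admissibility, $\kappa_i\in\Z_p$. The equations
\[
z_i=z_i(y_n)\,(a/p)^{m_i}(1+\kappa_it)
\]
define a morphism $\Spec\Z_p[[t]]\to\calY$ through $y_n$, because the coordinates are \'etale. Its tangent vector is $\xi$, and each $z_i$ pulls back to a unit times a power of $a$.

Let $\calO_0$ be the Witt ring of $\overline\F_p$, and put
\[
R=\calO_0[[t]][\pi]/(\pi^{e!}-a).
\]
This ring is regular with parameters $\pi,t$. The pullback of $\calW$ to $\calO_0[[t]][1/a]$ is \'etale of degree $e<p$. It is thus tamely ramified along the regular divisor $a=0$. By Abhyankar's lemma it splits completely over $R[1/\pi]$, and we take a section that induces the given place at $t=0$.

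\textbf{Case 2}: $p\mid N_0$. By compactness and the inverse function theorem, $Y(\Q_p)$ is covered by finitely many polydiscs $z=z^0+p^{c}u$. We take them so small that each is given by a morphism $\Spec\Z_p\langle u\rangle\to\calY$ whose generic fibre maps into one chart. Choose one that contains $y_n$, and put $\kappa_i=N_1\xi\log z_i$. By \eqref{E: admissible}, $\kappa_i\in p^{-1}N_1\Z_p$. If $v_p(N_1)$ exceeds a constant, the equations
\[
z_i=z_i(y_n)(1+\kappa_it)
\]
define a morphism $\Spec\Z_p\langle t\rangle\to\calY$ whose generic fibre avoids $D$.

The pullback of $W$ is an \'etale cover of degree $e$ of the closed unit disc. After a finite extension of constants, such a cover splits over a smaller disc whose radius depends only on $p$ and $e$ \cite[Theorem 2.1]{Lut93}. Multiplying $N_1$ by a further fixed power of $p$ rescales $t$, so we may assume that the cover splits over the closed unit disc. We then take $R=\calO[[t]]$, where $\calO$ is the ring of integers of a sufficiently large finite extension of $\Frac\calO_0$, and $\pi$ is a uniformizer of $\calO$.

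Only the finitely many primes of Case 2 impose a condition on $N_1$.
\end{proof}

\begin{lemma}
\label{L: small}
Let $\ve>0$. Suppose that $\xi\in T_{y_n}Y$ satisfies $|\xi\log f|\ll e^{\ve H_n}$ for all $f\in\Sigma$. Then at every complex embedding of $K_n$, the operator norm of $P_n(\xi)$ is at most $H_n^{O(1)}e^{r\ve H_n}$.
\end{lemma}

\begin{proof}
Cover $Y(\C)$ by finitely many coordinate polydiscs, each relatively compact in a larger one. In one that contains $y_n$, consider the arc
\[
z_i=z_i(y_n)(1+t\,\xi\log z_i),\qquad|t|<\rho=\delta e^{-\ve H_n},
\]
where $\delta>0$ is a small constant. Along the arc, $|z_i|\geq|z_i(y_n)|/2\geq e^{-O(H_n)}$. So the arc avoids $D$, and it lifts to $W$ through the given conjugate of $w_n$.

The map $\calW(\C)\to Y(\C)$ is a finite map of compact spaces. If $\delta$ is small enough, the lifted arc thus lies in one of a fixed finite family of open sets on which $\calE$ has a holomorphic frame that is uniformly comparable to an orthonormal one. Every unit vector in the fibre of $\calE$ at $t=0$ therefore extends to a section $s$ of bounded norm along the arc.

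The Hodge metric on $\omega$ differs from the fixed continuous metric by at most a power of the logarithm of the distance to $\overline V\setminus V$ \cite[V.4]{FC90}. By \L{}ojasiewicz's inequality, this distance is at least $e^{-O(H_n)}$ along the arc. Hence the Hodge norm of $s$ is at most $H_n^{O(1)}$. The lemma now follows from \eqref{E: phi}, \eqref{E: leading} and Proposition \ref{P: infinite}.
\end{proof}

\subsection{The contradiction}

\begin{proof}[Proof of Theorem \ref{T: main}]
Fix $\ve>0$ with $4g^2\ve<c_0$. By Theorem \ref{T: derivation}, for infinitely many $n$ the space $T_{y_n}Y$ has a basis of admissible vectors $\xi_j$ with $|\xi_j\log f|\leq e^{\ve H_n}$ for all $f\in\Sigma$. Since $P_n$ is a nonzero polynomial map of degree $r$, there is a combination $\xi=\sum_jb_j\xi_j$, with integers $0\leq b_j\leq r$, such that $P_n(\xi)\neq0$.

By Lemma \ref{L: integral}, $r!\,P_n(N_1\xi)$ is a nonzero homomorphism $E_n\to\calO_{K_n}$. The quotient of $E_n$ by its kernel is a line bundle. The degree of this line bundle is at most the average of the logarithms of the operator norms at the complex embeddings. By \eqref{E: positive} and Lemma \ref{L: small},
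\[
c_0H_n\leq4g^2\ve H_n+O(\log H_n).
\]
This is false for large $n$. So the counterexample fixed in \S\ref{S: Hodge} does not exist.
\end{proof}

\section{Applications}
\label{S: application}

In this section we apply Theorem \ref{T: main} to the universal family.

\begin{proof}[Proof of Corollary \ref{C: Coleman}]
Suppose first that $A$ is principally polarized. After an extension of degree bounded in terms of $g$, it defines a point of the fine moduli scheme with full level $3$ structure. We show by Noetherian induction that on each closed subvariety $V$ of this scheme, the points of bounded degree give finitely many endomorphism rings.

At a smooth point $x$ of $V$ that is not a jumping point, $\End(A_x)$ is isomorphic to the endomorphism ring of the generic fibre over $V$. Indeed, both are the intersection of the same $\Q$-algebra with $\End H_1(A_x,\Z)$. By Theorem \ref{T: main}, the remaining points of bounded degree lie in a proper closed subset of $V$. The inductive hypothesis applies to its components.

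In general, $B=(A\times A^\vee)^4$ is principally polarized by Zarhin's trick. So there are finitely many possibilities for the order $S=\End(B)$. Let $u\in S$ be the projector onto one factor $A$. Then $\End(A)=uSu$ is the endomorphism ring of the right $S$-lattice $uS$. By the Jordan--Zassenhaus theorem, there are only finitely many such lattices up to isomorphism for each $S$.
\end{proof}

\begin{cor}
Fix $g$ and $d$, and let $K$ range over the number fields of degree at most $d$.
\begin{itemize}
\item[(a)] For abelian varieties $A/K$ of dimension $g$, the order of $A(K)_{\mathrm{tors}}$ is bounded in terms of $g$ and $d$.
\item[(b)] Any two $K$-isogenous abelian varieties of dimension $g$ are linked by a $K$-isogeny of degree bounded in terms of $g$ and $d$.
\item[(c)] Only finitely many lattices occur as the N\'eron--Severi lattice of $X_{\overline K}$ for a K3 surface $X/K$.
\item[(d)] For K3 surfaces $X/K$, the order of $\Br(X_{\overline K})^{\Gal(\overline K/K)}$ is bounded in terms of $d$.
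\end{itemize}
\end{cor}

\begin{proof}
By \cite{OSZ21}, Coleman's conjecture in all dimensions and degrees is equivalent to its analogue for endomorphisms defined over $K$, and it implies (c) and (d). By \cite{Rem18}, that analogue implies (a) and (b).
\end{proof}

\end{document}
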